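\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=.9in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\tr}{tr}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Online semidefinite covering with a matrix variable\\ and its optimal competitive ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we determine the optimal competitive ratio of online covering when the decision variable is a positive semidefinite $d\times d$ matrix that may only grow in the Loewner order. For the trace objective, the ratio is $(1+o(1))(\ln d)^2/\pi^2$, whereas it is of order $\ln d$ for linear programs. The upper bound is attained by a deterministic algorithm that handles arbitrary convex covering constraints. The lower bound applies to randomized algorithms and uses $d$ linear constraints of rank one. For the Schatten $p$-norm, the optimal ratio is of order $\min\{p/(p-1),\ln d\}^2$. We further show that the dependence on the dimension disappears under two-sided constraints $-X\preceq B\preceq X$, for which a ratio below six is available in every Schatten norm. As an application, we find the asymptotically exact constant in the matrix Carleson embedding theorem, whose order of growth was established by Nazarov, Pisier, Treil and Volberg.
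\end{abstract}

\section{Introduction}\label{sec:intro}

Fractional covering is a basic building block in the design of online algorithms, with applications to set cover, caching and network design (e.g., \citealp{aaabn,bn}). A vector $x\in\mathbb{R}^d_+$ must satisfy constraints $\ip{c_n}{x}\geq1$, with $c_n\in\mathbb{R}^d_+$, which are disclosed one at a time. Its coordinates can be raised but never lowered, and their sum is compared with the optimum in hindsight. The best possible competitive ratio is of order $\ln d$, and it is achieved by multiplicative updates \citep{bn}.

The direct semidefinite analogue of this problem is
\begin{equation}\label{eq:sdp}
\text{minimize }\ \tr X\qquad\text{subject to }\ X\succeq0\ \text{ and }\ \tr(C_nX)\geq1,\quad n=1,2,\dots,
\end{equation}
where the $d\times d$ matrices $C_n\succeq0$ arrive online and successive solutions must satisfy $X_1\preceq X_2\preceq\cdots$. This is the natural form of irrevocability when $X$ is the covariance matrix of noise that has already been injected, or when $X=R^*R$ and rows can be appended to $R$ but not removed.

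Most of the literature on online semidefinite programming concerns scalar decision variables. \citet{ekn} obtain a logarithmic ratio for covering problems in which a growing \emph{vector} is subject to matrix inequalities, and \citet{esf} study resource allocation with a matrix-valued objective. With a matrix variable, the standard method breaks down. It expresses the solution as an exponential of the accumulated constraints, as in the matrix multiplicative weights method of \citet{ak}, but the exponential does not preserve the Loewner order. \citet{ntu} recently pointed out that the existing primal-dual algorithms do not carry over to matrix variables. They obtain a constant ratio for one particular program arising in online matrix factorization, which amounts to minimizing $\tr X$ subject to $X\succeq q_nq_n^*$. We are not aware of any polylogarithmic ratio for \eqref{eq:sdp}, or of a lower bound beyond the one inherited from linear programs.

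In this paper, we settle the problem. The optimal competitive ratio of \eqref{eq:sdp}, for deterministic as well as randomized algorithms, is
\begin{equation}\label{eq:main}
(1+o(1))\,\frac{(\ln d)^2}{\pi^2},\qquad d\to\infty.
\end{equation}
Hence, the loss of commutativity costs one more logarithm. Our algorithm moves in the direction $X^{1/2}C_nX^{1/2}$, which is positive semidefinite, so monotonicity is automatic. The usual entropy potential does not control this update. In its place, we write $X^{-1/2}$ as an integral of resolvents and use a separate telescoping sum for each resolvent. For the lower bound, we convert the Hilbert matrix example for the matrix Carleson embedding (\citealp{ntv}; see also \citealp{nptv}) into an oblivious adversary.

We also find the optimal order for every Schatten norm objective. We then identify a broad class of constraints with a dimension-free ratio, namely $-X\preceq B_n\preceq X$ for arbitrary Hermitian $B_n$. This extends the guarantee of \citet{ntu} to indefinite constraints of any rank and to all Schatten norms. Finally, the connection with the Carleson embedding can be run in reverse, and our algorithm shows that \eqref{eq:main} is also the best constant in that theorem.

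The rest of the paper is arranged as follows. In Section~\ref{sec:framework}, we describe the model and the algorithm and give matching upper and lower bounds. In Section~\ref{sec:two}, we treat two-sided constraints. Section~\ref{sec:carleson} contains the application to Carleson embeddings, and Section~\ref{sec:conclusion} concludes. All proofs are collected in the appendix.

\subsection*{Notation}

Matrices are $d\times d$ with $d\geq2$, and their entries may be real or complex. We write $\mathcal{H}_+$ for the cone of positive semidefinite matrices, and $A\preceq B$ if $B-A\in\mathcal{H}_+$. The Euclidean norm of a vector is $|\xi|$. The Schatten $p$-norm is $\norm{A}_p$, so that $\norm{A}_1=\tr A$ on $\mathcal{H}_+$ and $\norm{A}_\infty$ is the spectral norm. The conjugate exponent of $p\in[1,\infty]$ is $p'$, and $H_n=\sum_{i=1}^n1/i$.

We use the following standard facts without further comment (see \citealp{bhatia}). On positive definite matrices, $A\mapsto A^r$ preserves the order for $r\in[0,1]$, and $A\mapsto A^{-1}$ reverses it. The map $A\mapsto\tr A^r$ is concave for $r\in[0,1]$ and convex for $r\geq1$. The Schatten norms satisfy H\"older's inequality.

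\section{Theoretical framework}\label{sec:framework}

We allow for more general constraints than those in \eqref{eq:sdp}. At time $n$, the algorithm receives a set $K_n$, called a request.

\medskip
\noindent\textbf{Assumption (A):} Each $K_n$ is a nonempty, closed and convex subset of $\mathcal{H}_+$ with $K_n+\mathcal{H}_+\subseteq K_n$.
\medskip

This covers linear constraints $\tr(C_nX)\geq1$ with $0\neq C_n\succeq0$, and also matrix inequalities $X\succeq B_n$ with $B_n$ Hermitian. Knowing only $K_1,\dots,K_n$, the algorithm must choose $X_n\in K_n$ with $X_n\succeq X_{n-1}$, where $X_0=0$. The benchmark is
\[
\OPT_p(n)=\min\bigl\{\norm{A}_p: A\in K_1\cap\dots\cap K_n\bigr\}.
\]
An algorithm, possibly randomized, is $\rho$-competitive if $\E\norm{X_n}_p\leq\rho\,\OPT_p(n)$ for every $n$ and every fixed sequence of requests. We denote by $R_p(d)$ the infimum of the attainable $\rho$ under Assumption (A). A weighted objective $\tr(\Sigma X)$ with $\Sigma\succ0$ reduces to the case $p=1$ by the substitution $X\mapsto\Sigma^{1/2}X\Sigma^{1/2}$.

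All our algorithms are deterministic and share one design, which depends on a parameter $\delta\in(0,1)$. Given $Z\succ0$ and $0\neq D\succeq0$, the \emph{$\delta$-step from $Z$ in direction $D$} leads to
\begin{equation}\label{eq:step}
Z+\eta D,\qquad\text{where }\ \eta=\delta/\norm{Z^{-1/2}DZ^{-1/2}}_\infty.
\end{equation}
It satisfies $Z\preceq Z+\eta D\preceq(1+\delta)Z$ and $\det(Z+\eta D)\geq(1+\delta)\det Z$.

The output is zero as long as all requests contain zero. At the first request $K$ that does not, we set $Y_0=(\delta/d)\min_{A\in K}\norm{A}_\infty\,I$. From then on,
\begin{equation}\label{eq:init}
\norm{Y_0}_p\leq\delta\,\OPT_p(n),\qquad 1\leq p\leq\infty.
\end{equation}
The algorithm maintains iterates $Y_0\preceq Y_1\preceq\cdots$, which are numbered consecutively across requests. At time $n$, it takes steps until the current iterate belongs to $K_n$, and it returns that iterate as $X_n$.

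If $Y_j\notin K_n$, there is a matrix $C_j\succeq0$ such that
\begin{equation}\label{eq:sep}
\tr(C_jY_j)=1\leq\tr(C_jA)\qquad\text{for all }A\in K_n.
\end{equation}
Indeed, a linear functional that strictly separates $Y_j$ from $K_n$ is bounded below on $K_n+\mathcal{H}_+$. It is therefore given by a nonzero positive semidefinite matrix, which can be normalized since $Y_j\succ0$. From now on, $C_j$ refers to the matrix used in step $j$. For a linear request, it is a multiple of the constraint matrix.

\subsection{Upper bound for the trace}

For $p=1$, we take the $\delta$-step
\begin{equation}\label{eq:update}
Y_{j+1}=Y_j+\eta_j\Bigl(Y_j^{1/2}C_jY_j^{1/2}+\frac{\delta}{d}I\Bigr).
\end{equation}
For diagonal matrices, this is the familiar multiplicative update with a small uniform term. Its analysis rests on the following inequality, in which
\begin{equation}\label{eq:Gamma}
\Gamma=\frac{\ln d+2\ln(1+1/\delta)+4}{\pi(1-\sqrt\delta)}.
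\end{equation}

\begin{proposition}\label{prop:path}
Let $Y_0$ be any positive multiple of $I$. Let $Y_1,\dots,Y_J$ be generated by \eqref{eq:update} from any matrices $C_j\succeq0$ with $\tr(C_jY_j)=1$. Then, for every $A\succeq0$,
\begin{equation}\label{eq:path}
\sum_{j<J}\eta_j\sqrt{\tr(C_jA)}\leq\Gamma\sqrt{\tr A}\,\sqrt{\tr Y_J}.
\end{equation}
\end{proposition}

Proposition~\ref{prop:path} does not require $A$ to be feasible, which matters in Section~\ref{sec:carleson}. When $A$ is feasible, each square root on the left-hand side of \eqref{eq:path} is at least one. Since step $j$ costs $(1+\delta)\eta_j$, we arrive at the main upper bound.

\begin{theorem}\label{thm:upper}
Suppose that Assumption (A) holds and set $\rho=((1+\delta)\Gamma+\sqrt\delta)^2$. Then the algorithm \eqref{eq:update} satisfies
\[
\tr X_n\leq\rho\,\OPT_1(n)\qquad\text{for all }n.
\]
If $\OPT_1(n)>0$, it takes at most $d\ln(\rho\,\OPT_1(n)/\tr Y_0)/\ln(1+\delta)$ steps in total up to time $n$.
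\end{theorem}

Each step consists of one separation \eqref{eq:sep} and a bounded number of spectral decompositions. The bound on the number of steps does not involve the number of requests.

\subsection{Optimality}

Let $r_1,\dots,r_d$ be independent uniform signs and let $e_1,\dots,e_d$ be the standard basis. Following \citet{ntv}, consider the vectors
\begin{equation}\label{eq:phi}
\varphi_n=\sum_{i=1}^n\frac{r_i}{n-i+1}\,e_i,\qquad n=1,\dots,d.
\end{equation}
The vector $g=\sum_{i=1}^dr_ie_i$ satisfies $\ip{\varphi_n}{g}=H_n$, whatever the signs are. Hence, the matrix $gg^*$, whose Schatten norms all equal $d$, belongs to each of the requests
\begin{equation}\label{eq:hard}
K_n=\bigl\{X\succeq0:\ip{\varphi_n}{X\varphi_n}\geq H_n^2\bigr\},\qquad n=1,\dots,d.
\end{equation}
An online algorithm, however, sees only one new sign at a time.

\begin{theorem}\label{thm:lower}
On the requests \eqref{eq:hard}, every randomized online algorithm satisfies
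\[
\E\tr X_d\geq\frac1{\pi^2}\sum_{n=1}^dH_n^2,
\]
where the expectation is also taken over the signs.
\end{theorem}

In particular, the bound holds for some fixed choice of signs. Moreover, $d^{-1}\sum_{n\leq d}H_n\geq d^{-1}\ln d!\geq\ln d-1$. Combining this with Theorem~\ref{thm:upper} for $\delta=(1+\ln d)^{-2}$ gives \eqref{eq:main} in the following form.

\begin{corollary}\label{cor:sharp}
As $d\to\infty$,
\[
\frac{(\ln d-1)^2}{\pi^2}\leq R_1(d)\leq\frac{(\ln d+4\ln\ln d+O(1))^2}{\pi^2}.
\]
The same bounds hold if only deterministic algorithms are allowed, or if all requests are linear constraints of rank one.
\end{corollary}

For linear programs whose constraints have at most $k$ nonzero coefficients, the ratio improves to $O(\ln k)$ \citep{gn}. Corollary~\ref{cor:sharp} shows that there is no such improvement with rank in place of sparsity.

\subsection{Schatten norm objectives}

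For $1<p<2$, we take the $\delta$-step from $Y_j$ in direction $Y_j^{1-p/2}C_jY_j^{1-p/2}$. For $2\leq p<\infty$, we obtain $Y_{j+1}^{p-1}$ by a $\delta$-step from $Y_j^{p-1}$ in direction $C_j$. The second rule is the usual primal-dual update. It is monotone in this range because $1/(p-1)\leq1$.

\begin{theorem}\label{thm:schatten}
Let $1\leq p\leq\infty$ and $m=\min\{p',1+\ln d\}$. Then
\begin{equation}\label{eq:schatten}
\frac{m^2}{12e\pi^2}\leq R_p(d)\leq e\,m^2.
\end{equation}
Moreover, $R_p(d)\leq p/(p-1)^2$ for $1<p<2$ and $R_p(d)\leq p'$ for $p\geq2$. All upper bounds are obtained with deterministic algorithms.
\end{theorem}

Thus, the dimension-free ratio grows like $(p-1)^{-2}$ as $p\downarrow1$. The same order occurs for the best constant in the noncommutative Doob inequality \citep{jx}.

\section{Two-sided constraints}\label{sec:two}

We now consider requests of the form
\begin{equation}\label{eq:two}
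K_n=\{X:-X\preceq B_n\preceq X\},
\end{equation}
where $B_n$ is Hermitian. If the $B_n$ commute, the running maximum $\max_{k\leq n}|B_k|$ is an optimal online solution. In general, two matrices have no least upper bound, and the optimal majorants need not increase with $n$. The value $\OPT_p(n)$ is the usual substitute for the norm of the maximum (see \citealp{junge}). The question is therefore whether matrices have a running maximum, up to a constant factor.

\begin{example}
Let $B_n=e_de_n^*+e_ne_d^*$ for $n\leq k=d-1$. The matrices $|B_n|=e_de_d^*+e_ne_n^*$ commute, and their running maximum ends at $I$, which has trace $k+1$. On the other hand, $k^{1/2}e_de_d^*+k^{-1/2}\sum_{n\leq k}e_ne_n^*$ is feasible and has trace $2\sqrt k$. Thus, reducing \eqref{eq:two} to positive constraints by taking absolute values can lose a polynomial factor.
\end{example}

Suppose that $Y_j\notin K_n$. Let $P_j\neq0$ be the spectral projection of $Y_j^{-1/2}B_nY_j^{-1/2}$ for the eigenvalues outside $[-1,1]$, and set $V_j=Y_j^{1/2}P_jY_j^{1/2}$. We use one of two rules.
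\begin{itemize}
\item[(L)] Obtain $Y_{j+1}$ by a $\delta$-step from $Y_j$ in direction $D_j=\int_0^\infty e^{-sY_j^p}V_je^{-sY_j^p}\dd s$. This matrix solves the Lyapunov equation $Y_j^pD_j+D_jY_j^p=V_j$.
\item[(R)] Obtain $Y_{j+1}^{p+1}$ by a $\delta$-step from $Y_j^{p+1}$ in direction $V_j$.
\end{itemize}
Rule (R) takes a root of an accumulated matrix, a device familiar from adaptive gradient methods \citep{dhs}.

\begin{theorem}\label{thm:two}
Let $\varepsilon>0$ and $1\leq p<\infty$, and let $\delta$ be sufficiently small in terms of $\varepsilon$ and $p$. On requests of the form \eqref{eq:two}, in every dimension:
\begin{itemize}
\item[(i)] rule (L) is $(4p+\varepsilon)$-competitive if $p\leq2$;
\item[(ii)] rule (R) is $\bigl(\frac{p+1}{p-1}+\varepsilon\bigr)$-competitive if $p>1$;
\item[(iii)] rule (R) is $\bigl(1+\frac1p+\varepsilon\bigr)$-competitive if all $B_n\succeq0$.
\end{itemize}
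\end{theorem}

Using (i) for $p\leq10/7$ and (ii) otherwise gives a ratio below six for every finite $p$, while $R_\infty(d)=1$. For $p=1$ and $B_n=q_nq_n^*$, a constant ratio is due to \citet{ntu}. The main difficulty here is the indefinite case near $p=1$, where the bound in (ii) blows up.

\section{Application to matrix Carleson embeddings}\label{sec:carleson}

Consider a finite probability space with a filtration $(\mathcal{F}_n)_{n=1}^N$ and conditional expectations $\E_n$. An adapted sequence $(\alpha_n)$ in $\mathcal{H}_+$ is a \emph{Carleson sequence} if
\begin{equation}\label{eq:carleson}
\E_n\sum_{k\geq n}\alpha_k\preceq I,\qquad n=1,\dots,N.
\end{equation}
Such sequences are dual to online solutions. If $0=X_0\preceq X_1\preceq\dots\preceq X_N$ is adapted, summation by parts gives
\begin{equation}\label{eq:abel}
\E\sum_{k}\tr(\alpha_kX_k)=\E\sum_{n}\tr\Bigl((X_n-X_{n-1})\,\E_n\sum_{k\geq n}\alpha_k\Bigr)\leq\E\tr X_N.
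\end{equation}

Let $\mathcal{C}(d)$ be the smallest constant such that
\begin{equation}\label{eq:embedding}
\E\sum_n\ip{\E_nf}{\alpha_n\E_nf}\leq\mathcal{C}(d)\,\E|f|^2
\end{equation}
for all such filtrations, all Carleson sequences and all random vectors $f$. The dyadic embedding theorem on $[0,1]$ follows by letting the number of generations grow. In that setting, the constant is known to be of order $(\ln d)^2$; see \citet{ntv}, \citet{katz} and \citet{nptv}. Proposition~\ref{prop:path} identifies the leading coefficient.

\begin{theorem}\label{thm:carleson}
As $d\to\infty$, it holds that $\sqrt{\mathcal{C}(d)}=\pi^{-1}\ln d+O(\ln\ln d)$. The same is true when only dyadic filtrations are considered.
\end{theorem}

In the scalar case, \eqref{eq:embedding} is usually proved by bounding the sum by a maximal function and then applying Doob's inequality. Theorem~\ref{thm:two} shows that the first step holds for matrices with no loss in the dimension. By duality, we also obtain a matrix form of the equivalence between Carleson and sparse sequences (for the scalar case, see \citealp{hanninen}).

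\begin{corollary}\label{cor:sparse}
Let $(\alpha_n)$ be a Carleson sequence.
\begin{itemize}
\item[(i)] For every adapted Hermitian sequence $(B_n)$,
\[
\E\sum_n|\tr(\alpha_nB_n)|\leq4\,\E\min\{\tr A:-A\preceq B_n\preceq A\text{ for all }n\}.
\]
If all $B_n\succeq0$, the constant $4$ can be replaced by $2$.
\item[(ii)] There are random matrices $\beta_n\succeq0$, not necessarily adapted, such that $\sum_n\beta_n\preceq2I$ and $\alpha_n\preceq\E_n\beta_n$ for all $n$.
\end{itemize}
\end{corollary}

Conversely, any adapted sequence dominated as in (ii) satisfies \eqref{eq:carleson} with $2I$ in place of $I$.

\section{Conclusion}\label{sec:conclusion}

In this paper, we show that online covering with a matrix variable has optimal competitive ratio $(1+o(1))(\ln d)^2/\pi^2$, and we determine the optimal order for all Schatten norms. Two-sided constraints admit a constant ratio. The same analysis gives the leading constant in the matrix Carleson embedding theorem. We do not know the correct second-order term in Corollary~\ref{cor:sharp}, the best constants in Theorem~\ref{thm:two}, or the optimal ratio for a general unitarily invariant norm.

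\appendix
\section{Appendix of proofs}

Throughout, $\Delta_j=Y_{j+1}-Y_j$. We first record three consequences of taking small steps.

\begin{lemma}\label{lem:steps}
Let $Y_a,\dots,Y_b$ be positive definite with $0\preceq\Delta_j\preceq\delta Y_j$. Below, sums are over $a\leq j<b$.
\begin{itemize}
\item[(i)] For every $A\succeq0$,
\[
\sum_j(Y_j+A)^{-1}\Delta_j(Y_j+A)^{-1}\preceq(1+\delta)\bigl[(Y_a+A)^{-1}-(Y_b+A)^{-1}\bigr].
\]
\item[(ii)] For every $\theta\in(0,1)$ and every vector $\xi$,
\[
\Bigl(\sum_j\ip{\xi}{Y_j^{-\theta}\Delta_jY_j^{-\theta}\xi}\Bigr)^{1/2}\leq\sqrt{1+\delta}\,\frac{\sin\pi\theta}{\pi}\int_0^\infty\lambda^{-\theta}\ip{\xi}{Q_\lambda\xi}^{1/2}\dd\lambda,
\]
where $Q_\lambda=(Y_a+\lambda I)^{-1}-(Y_b+\lambda I)^{-1}$.
\item[(iii)] For $1\leq p\leq2$, it holds that $\tr Y_b^p-\tr Y_a^p\leq p(1+\delta)\sum_j\tr(Y_j^{p-1}\Delta_j)$.
\end{itemize}
\end{lemma}

\begin{proof}
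For (i), put $Z=Y_j+A$ and $E=Z^{-1/2}\Delta_jZ^{-1/2}$, so that $0\preceq E\preceq\delta I$. Then
\[
Z^{-1}-(Z+\Delta_j)^{-1}=Z^{-1/2}E(I+E)^{-1}Z^{-1/2}\succeq(1+\delta)^{-1}Z^{-1}\Delta_jZ^{-1},
\]
and the left-hand side telescopes.

The left-hand side of (ii) is the Euclidean norm of the concatenated vector $(\Delta_j^{1/2}Y_j^{-\theta}\xi)_j$. Insert the representation
\[
Y_j^{-\theta}=\frac{\sin\pi\theta}{\pi}\int_0^\infty\lambda^{-\theta}(Y_j+\lambda I)^{-1}\dd\lambda,
\]
move the norm inside the integral, and apply (i) with $A=\lambda I$.

For (iii), convexity gives $\tr Y_{j+1}^p-\tr Y_j^p\leq p\tr(Y_{j+1}^{p-1}\Delta_j)$, and $Y_{j+1}^{p-1}\preceq(1+\delta)Y_j^{p-1}$ because $p-1\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:path}]
By \eqref{eq:update}, $\tr\Delta_j=(1+\delta)\eta_j$ and $\Delta_j\succeq(\delta\eta_j/d)I$. As $Y_0$ is a multiple of $I$, it follows that
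\begin{equation}\label{eq:floor}
Y_j\succeq\frac{\delta}{1+\delta}\,\frac{\tr Y_j}{d}\,I\qquad\text{for all }j.
\end{equation}
Fix an integer $k\geq0$ and put $u=\delta^k\tr Y_J$. Let $\mathcal{J}_k$ be the set of $j<J$ with $\delta u<\tr Y_{j+1}\leq u$. These sets partition $\{0,\dots,J-1\}$ into intervals. Suppose that $\mathcal{J}_k=\{a,\dots,b-1\}$ is nonempty. Then $\tr Y_a\geq\tr Y_{a+1}/(1+\delta)>\delta u/(1+\delta)$, so \eqref{eq:floor} shows that
\[
lI\preceq Y_a\preceq Y_b\preceq uI,\qquad\text{where }\ l=\frac{\delta^2u}{(1+\delta)^2d}.
\]
Consequently,
\[
Q_\lambda\preceq\Bigl(\frac1{\lambda+l}-\frac1{\lambda+u}\Bigr)I\preceq\min\Bigl\{\frac1l,\frac1\lambda,\frac{u}{\lambda^2}\Bigr\}I.
\]
We use the three bounds on $(0,l)$, $(l,u)$ and $(u,\infty)$, respectively. For a unit vector $\xi$, this gives
\[
\int_0^\infty\lambda^{-1/2}\ip{\xi}{Q_\lambda\xi}^{1/2}\dd\lambda\leq2+\ln(u/l)+2=\ln d+2\ln(1+1/\delta)+4=:\Lambda.
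\]
Since $\eta_jC_j\preceq Y_j^{-1/2}\Delta_jY_j^{-1/2}$, Lemma~\ref{lem:steps}(ii) with $\theta=1/2$ yields
\[
\sum_{j\in\mathcal{J}_k}\eta_jC_j\preceq(1+\delta)\frac{\Lambda^2}{\pi^2}I.
\]
Moreover, $(1+\delta)\sum_{j\in\mathcal{J}_k}\eta_j\leq\tr Y_b\leq u$. By the Cauchy--Schwarz inequality,
\[
\sum_{j\in\mathcal{J}_k}\eta_j\sqrt{\tr(C_jA)}\leq\Bigl(\sum_{j\in\mathcal{J}_k}\eta_j\Bigr)^{1/2}\Bigl(\sum_{j\in\mathcal{J}_k}\eta_j\tr(C_jA)\Bigr)^{1/2}\leq\frac{\Lambda}{\pi}\,\delta^{k/2}\sqrt{\tr Y_J}\,\sqrt{\tr A}.
\]
Summing over $k\geq0$ gives \eqref{eq:path}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $Y_J$ be any iterate produced up to time $n$, and let $A\in K_1\cap\dots\cap K_n$. By \eqref{eq:sep}, $\tr(C_jA)\geq1$ for $j<J$. Proposition~\ref{prop:path} therefore implies that
\[
\tr Y_J=\tr Y_0+(1+\delta)\sum_{j<J}\eta_j\leq\tr Y_0+(1+\delta)\Gamma\sqrt{\tr A}\,\sqrt{\tr Y_J}.
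\]
Dividing by $\sqrt{\tr Y_J}\geq\sqrt{\tr Y_0}$, we obtain
\begin{equation}\label{eq:anystart}
\sqrt{\tr Y_J}\leq\sqrt{\tr Y_0}+(1+\delta)\Gamma\sqrt{\tr A}.
\end{equation}
With $A$ optimal, \eqref{eq:init} gives $\tr Y_J\leq\rho\,\OPT_1(n)$. Finally, by the arithmetic-geometric mean inequality,
\[
(1+\delta)^J\leq\frac{\det Y_J}{\det Y_0}\leq\Bigl(\frac{\tr Y_J}{\tr Y_0}\Bigr)^d.
\]
This bounds $J$ as claimed. In particular, each request is met after finitely many steps.
\end{proof}

The last argument applies to all our algorithms. Each step multiplies the determinant by at least a fixed factor greater than one, so a bound on $\norm{Y_J}_p$ that is uniform in $J$ implies termination. We do not repeat this below.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By conditioning on its internal randomness, we may assume that the algorithm is deterministic. Then $(X_n)$ is adapted to $\mathcal{F}_n=\sigma(r_1,\dots,r_n)$. Let $\Pi_n$ be the projection onto the first $n$ coordinates. For $k\geq n$, independence of the signs gives
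\[
\E_n[\varphi_k\varphi_k^*]=\Pi_n\varphi_k\varphi_k^*\Pi_n+\sum_{n<i\leq k}\frac{e_ie_i^*}{(k-i+1)^2}.
\]
Summed over $k\geq n$, the second term is at most $(\pi^2/6)(I-\Pi_n)$. For the first term, we use Hilbert's inequality, which states that the matrix $(1/(s+t+1))_{s,t\geq0}$ has norm $\pi$ on $\ell_2$ \citep[Chapter IX]{hlp}. For every vector $\xi$, it yields
\[
\sum_{k\geq n}|\ip{\Pi_n\varphi_k}{\xi}|^2=\sum_{k\geq n}\Bigl|\sum_{i\leq n}\frac{r_i\xi_i}{(k-n)+(n-i)+1}\Bigr|^2\leq\pi^2|\Pi_n\xi|^2.
\]
Hence, $\alpha_n=\pi^{-2}\varphi_n\varphi_n^*$ satisfies \eqref{eq:carleson}. Since $\tr(\alpha_nX_n)\geq H_n^2/\pi^2$, the result follows from \eqref{eq:abel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:schatten}]
Let $A$ attain $\OPT_p(n)$ and let $Y_J$ be an iterate produced up to time $n$. Put $S=\sum_{j<J}\eta_jC_j$. By \eqref{eq:sep},
\begin{equation}\label{eq:dual}
\sum_{j<J}\eta_j\leq\tr(AS).
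\end{equation}

Suppose first that $1<p<2$ and set $\theta=1-p/2\in(0,1/2)$. Then $S=\sum_jY_j^{-\theta}\Delta_jY_j^{-\theta}$. Let $\xi$ be a unit vector and $\mu=\ip{\xi}{Y_J\xi}$. Since $Q_\lambda\preceq\lambda^{-1}I-(Y_J+\lambda I)^{-1}$, we have $\ip{\xi}{Q_\lambda\xi}\leq\min\{1/\lambda,\mu/\lambda^2\}$. Splitting the integral at $\mu$,
\[
\int_0^\infty\lambda^{-\theta}\ip{\xi}{Q_\lambda\xi}^{1/2}\dd\lambda\leq\mu^{1/2-\theta}\Bigl(\frac1{1/2-\theta}+\frac1\theta\Bigr)=\frac{\mu^{(p-1)/2}}{\theta(p-1)}.
\]
As $\sin\pi\theta\leq\pi\theta$, Lemma~\ref{lem:steps}(ii) shows that
\[
\ip{\xi}{S\xi}\leq\frac{1+\delta}{(p-1)^2}\ip{\xi}{Y_J\xi}^{p-1}.
\]
Write $A=\sum_is_i\xi_i\xi_i^*$ in an orthonormal eigenbasis. Jensen's inequality gives $\sum_i\ip{\xi_i}{Y_J\xi_i}^p\leq\tr Y_J^p$, so by H\"older's inequality,
\begin{equation}\label{eq:AS}
\tr(AS)\leq\frac{1+\delta}{(p-1)^2}\sum_is_i\ip{\xi_i}{Y_J\xi_i}^{p-1}\leq\frac{1+\delta}{(p-1)^2}\norm{A}_p\norm{Y_J}_p^{p-1}.
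\end{equation}
Furthermore, $\tr(Y_j^{p-1}\Delta_j)=\eta_j\tr(C_jY_j)=\eta_j$. We combine Lemma~\ref{lem:steps}(iii) with \eqref{eq:dual} and \eqref{eq:AS} and divide by $\norm{Y_J}_p^{p-1}\geq\norm{Y_0}_p^{p-1}$ to get
\[
\norm{Y_J}_p\leq\norm{Y_0}_p+\frac{p(1+\delta)^2}{(p-1)^2}\norm{A}_p.
\]
In view of \eqref{eq:init}, letting $\delta\downarrow0$ proves that $R_p(d)\leq p/(p-1)^2$.

Next, let $2\leq p<\infty$ and $M_j=Y_j^{p-1}$. Taking roots in $M_j\preceq M_{j+1}\preceq(1+\delta)M_j$ gives $Y_j\preceq Y_{j+1}\preceq(1+\delta)Y_j$. By convexity of $M\mapsto\tr M^{p'}$,
\[
\tr Y_{j+1}^p-\tr Y_j^p\leq p'\eta_j\tr(C_jY_{j+1})\leq p'(1+\delta)\eta_j.
\]
Since $S\preceq M_J$, we have $\tr(AS)\leq\norm{A}_p\norm{Y_J}_p^{p-1}$. As before, we conclude that $R_p(d)\leq p'$. For $p=\infty$, the choice $X_n=\OPT_\infty(n)I$ is feasible, increasing and optimal.

We have shown that $R_p(d)\leq(p')^2$ for all $p>1$, which gives the upper bound in \eqref{eq:schatten} when $m=p'$. Otherwise, define $q>p$ by $q'=m=1+\ln d$ and run the algorithm for the Schatten $q$-norm. Since $\norm{X}_p\leq d^{1/q'}\norm{X}_q\leq e\norm{X}_q$ and $\OPT_q\leq\OPT_p$, we obtain $R_p(d)\leq em^2$.

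For the lower bound, let $k=\lfloor e^{m-1}\rfloor\in\{1,\dots,d\}$ and use the requests \eqref{eq:hard} in the first $k$ coordinates. Then $\OPT_p(k)\leq k$. Theorem~\ref{thm:lower} applies to the upper left $k\times k$ blocks of the outputs. As $H_n\geq(n/k)H_k$ for $n\leq k$, it gives $\E\tr(\Pi_kX_k)\geq kH_k^2/(3\pi^2)$. Finally, $\tr(\Pi_kX_k)\leq k^{1/p'}\norm{X_k}_p\leq e\norm{X_k}_p$ and $H_k\geq\max\{1,\ln(k+1)\}\geq m/2$.
\end{proof}

The next lemma replaces the linear separation \eqref{eq:sep} in the two-sided case. Roughly speaking, it says that any feasible matrix is at least as large as the current iterate in half of the violated directions.

\begin{lemma}\label{lem:half}
Let $Y,A\succ0$ and $-A\preceq B\preceq A$. Let $P$ be the spectral projection of $G=Y^{-1/2}BY^{-1/2}$ for the eigenvalues outside $[-1,1]$, and let $V=Y^{1/2}PY^{1/2}$. Then
\begin{equation}\label{eq:half}
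\tr\bigl(V(Y+A)^{-1}\bigr)\leq\tfrac12\tr(VY^{-1}).
\end{equation}
If $B\succeq0$, it also holds that $\tr(VA^{-1})\leq\tr(VY^{-1})$.
\end{lemma}

\begin{proof}
Put $\widehat A=Y^{-1/2}AY^{-1/2}$, so that $-\widehat A\preceq G\preceq\widehat A$, and note that $\tr(VY^{-1})=\tr P$. If $B\succeq0$, then $P\preceq G\preceq\widehat A$. Hence $P\widehat A^{-1}P\preceq P$, which is the second claim.

With $R=(I+\widehat A)^{-1}$, the first claim reads $\tr(PR)\leq\frac12\tr P$. Let $S$ be the inverse of $PRP$ on the range of $P$, extended by zero, and put $Z=RS$. Then $PZ=P$ and $Z^*(I+\widehat A)Z=S$. Write $Z=P+E$, where $PE=0$. Since $G$ commutes with $P$ and has norm at most one on the kernel of $P$,
\[
S=Z^*Z+Z^*\widehat AZ\succeq P+E^*E\pm(GP+E^*GE)\succeq P\pm GP.
\]
Also, $S-P\succeq Z^*\widehat AZ$ is positive definite on the range of $P$.

For the rest of the proof, all matrices are restricted to the range of $P$. There, $T=S-I\succ0$ satisfies $-T\preceq G\preceq T$, and $G^2\succeq I$. The first property means that $T^{-1/2}GT^{-1/2}$ is a contraction, so $GT^{-1}G\preceq T$. Moreover, $GT^{-1}G$ has the same eigenvalues as $T^{-1/2}G^2T^{-1/2}\succeq T^{-1}$. Therefore,
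\[
\tr(I+T)^{-1}\leq\tr(I+GT^{-1}G)^{-1}\leq\tr(I+T^{-1})^{-1}=\tr P-\tr(I+T)^{-1}.
\]
Since $\tr(I+T)^{-1}=\tr(PR)$, this proves \eqref{eq:half}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $Y_J$ be an iterate produced up to time $n$, and let $A\succ0$ belong to $K_1\cap\dots\cap K_n$. Adding a small multiple of $I$ to an optimal matrix shows that $\norm{A}_p$ can be taken arbitrarily close to $\OPT_p(n)$.

(i) Put $Z_j=Y_j+A$ and $t_j=\tr(Y_j^{p-1}\Delta_j)$. Under rule (L), $\eta_jV_j=Y_j^p\Delta_j+\Delta_jY_j^p$. Using $Y_jZ_j^{-1}=I-AZ_j^{-1}$, we find that
\[
\eta_j\tr(V_jY_j^{-1})=2t_j,\qquad\eta_j\tr(V_jZ_j^{-1})=2t_j-2\operatorname{Re}\tr(\Delta_jY_j^{p-1}AZ_j^{-1}).
\]
Let $U=Y_J^{p-1}$. By \eqref{eq:half} and the Cauchy--Schwarz inequality,
\[
t_j\leq2\operatorname{Re}\tr(\Delta_jY_j^{p-1}AZ_j^{-1})\leq2\,\norm{\Delta_j^{1/2}Y_j^{p-1}U^{-1/2}}_2\,\norm{U^{1/2}AZ_j^{-1}\Delta_j^{1/2}}_2.
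\]
As $p\leq2$, we have $U^{-1}\preceq Y_j^{1-p}$, so the first norm is at most $\sqrt{t_j}$. Hence $t_j\leq4\tr(AUA\,Z_j^{-1}\Delta_jZ_j^{-1})$. By Lemma~\ref{lem:steps}(i), $\sum_jZ_j^{-1}\Delta_jZ_j^{-1}\preceq(1+\delta)A^{-1}$, and therefore
\[
\sum_{j<J}t_j\leq4(1+\delta)\tr(AU)\leq4(1+\delta)\norm{A}_p\norm{Y_J}_p^{p-1}.
\]
Lemma~\ref{lem:steps}(iii) now gives $\norm{Y_J}_p\leq\norm{Y_0}_p+4p(1+\delta)^2\norm{A}_p$, and \eqref{eq:init} completes the proof of (i).

(ii) Put $M_j=Y_j^{p+1}$ and $y=\norm{Y_J}_p$. Taking roots shows that $Y_j\preceq Y_{j+1}\preceq(1+\delta)Y_j$. We may assume that $y\geq\norm{A}_p$, in which case \eqref{eq:init} implies $\tr Y_0^p\leq\delta y^p$. By concavity of $M\mapsto\tr M^{p/(p+1)}$,
\[
\tr Y_{j+1}^p-\tr Y_j^p\geq\frac{p}{p+1}\,\eta_j\tr(V_jY_{j+1}^{-1})\geq\frac{\eta_j\tr(V_jY_j^{-1})}{\kappa},\qquad\kappa=(1+\delta)\Bigl(1+\frac1p\Bigr).
\]
Thus, $\sum_{j<J}\eta_j\tr(V_jY_j^{-1})\leq\kappa y^p$. Let $W=Y_J+A$. Since $W\succeq Y_j+A$ and $M_J=M_0+\sum_{j<J}\eta_jV_j$, the bound \eqref{eq:half} gives
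\begin{equation}\label{eq:MW}
\tr(M_JW^{-1})\leq\tr Y_0^p+\tfrac12\kappa y^p\leq(\delta+\kappa/2)y^p.
\end{equation}
On the other hand, for every $W\succ0$, H\"older's inequality yields
\begin{equation}\label{eq:holder}
y^{p+1}=\norm{M_J^{1/2}}_{2p/(p+1)}^2\leq\norm{M_J^{1/2}W^{-1/2}}_2^2\,\norm{W^{1/2}}_{2p}^2=\tr(M_JW^{-1})\norm{W}_p.
\end{equation}
It follows that $y\leq(\delta+\kappa/2)(y+\norm{A}_p)$. As $\delta\downarrow0$, the factor $\delta+\kappa/2$ tends to $(p+1)/(2p)<1$. Rearranging proves (ii).

(iii) We argue as in (ii), now with $W=Y_0+A$ and the second part of Lemma~\ref{lem:half}. In place of \eqref{eq:MW}, this gives $\tr(M_JW^{-1})\leq(\delta+\kappa)y^p$. By \eqref{eq:holder} and \eqref{eq:init}, $y\leq(\delta+\kappa)(1+\delta)\norm{A}_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:carleson}]
For the lower bound, take $f=g$ and the Carleson sequence $\alpha_n=\pi^{-2}\varphi_n\varphi_n^*$ from the proof of Theorem~\ref{thm:lower}, whose filtration is dyadic. Since $\ip{\varphi_n}{\E_ng}=H_n$ and $|g|^2=d$, we get $\mathcal{C}(d)\geq\pi^{-2}d^{-1}\sum_nH_n^2\geq\pi^{-2}(\ln d-1)^2$ for $d\geq3$.

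For the upper bound, let $f_n=\E_nf$. At each sample point, consider the requests
\[
K_n=\bigl\{X\succeq0:\tr(\alpha_nX)\geq\ip{f_n}{\alpha_nf_n}\bigr\}.
\]
Run \eqref{eq:update} from the deterministic matrix $Y_0=\varepsilon I$, with $C_j=\alpha_n/\tr(\alpha_nY_j)$ at time $n$. The algorithm terminates by \eqref{eq:anystart}. The steps taken at time $n$, including their number and the values of $\eta_j$ and $C_j$, are $\mathcal{F}_n$-measurable. For each of them, $Y_j\notin K_n$, so Jensen's inequality gives
\[
1<|C_j^{1/2}f_n|\leq\E_n|C_j^{1/2}f|.
\]
We apply Proposition~\ref{prop:path} at each sample point with $A=ff^*$ and obtain
\[
\E\sum_j\eta_j\leq\E\sum_j\eta_j|C_j^{1/2}f|\leq\Gamma\,\E\bigl[|f|\sqrt{\tr X_N}\bigr]\leq\Gamma\,(\E|f|^2)^{1/2}(\E\tr X_N)^{1/2}.
\]
Since $\tr X_N=\varepsilon d+(1+\delta)\sum_j\eta_j$, it follows that
\[
(\E\tr X_N)^{1/2}\leq\sqrt{\varepsilon d}+(1+\delta)\Gamma\,(\E|f|^2)^{1/2}.
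\]
By feasibility and \eqref{eq:abel}, the left-hand side of \eqref{eq:embedding} is at most $\E\tr X_N$. Letting $\varepsilon\downarrow0$ gives $\sqrt{\mathcal{C}(d)}\leq(1+\delta)\Gamma$. It remains to choose $\delta=(1+\ln d)^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sparse}]
Apply Theorem~\ref{thm:two}(i) or (iii) with $p=1$ at each sample point. The output is adapted and increasing, and $|\tr(\alpha_nB_n)|\leq\tr(\alpha_nX_n)$. Part (i) follows from \eqref{eq:abel} by letting $\varepsilon\downarrow0$.

For (ii), let $\mathcal{S}$ be the set of adapted Hermitian sequences $(\gamma_n)$ such that $\gamma_n\preceq\E_n\beta_n$ for some $\beta_n\succeq0$ with $\sum_n\beta_n\preceq2I$. It is the sum of a compact convex set and a closed convex cone, so it is closed and convex. If $(\alpha_n)\notin\mathcal{S}$, there is an adapted Hermitian sequence $(B_n)$ with
\[
\E\sum_n\tr(\alpha_nB_n)>\sup_{\gamma\in\mathcal{S}}\E\sum_n\tr(\gamma_nB_n).
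\]
The supremum is finite, which forces $B_n\succeq0$. It therefore equals
\[
2\,\E\max\Bigl\{\sum_n\tr(\beta_nB_n):\beta_n\succeq0,\ \sum_n\beta_n\preceq I\Bigr\}=2\,\E\min\{\tr A:A\succeq B_n\text{ for all }n\},
\]
where we use semidefinite duality and the strict feasibility of both programs. This contradicts (i).
\end{proof}

\end{document}
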